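\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\wi}{\mathbf{i}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[The sharp modulus of continuity]{The sharp modulus of continuity for the continuity equation with Sobolev vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the moduli of continuity $\omega$ for which the continuity equation has unique $L^q$ solutions for every incompressible vector field in $W^{1,p}\cap C^\omega$, $p>1$. For integrable densities and $p<d$ the condition is $\int_0 r^{-p/d}\omega(r)^{p/d-1}dr=\infty$. A different threshold appears at $p=d$.
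\end{abstract}

\maketitle

\section{Introduction}

This paper is about weak (distributional) solutions of
\begin{equation}\label{eq:CE}
\partial_t\rho+\dv(\rho u)=0,\qquad \dv u=0
\end{equation}
on $[0,1]\times\T^d$, where $\T^d=\R^d/\mathbb Z^d$ and $d\ge2$. Modena and Sz\'ekelyhidi \cite{MS} showed that, for $d\geq3$, integrable solutions need not be unique when $u$ is continuous and lies in $W^{1,p}$ for all $p<d-1$. We find exactly how much continuity restores uniqueness, in terms of $p$ and of the integrability $q$ of the density.

A \emph{modulus} is a continuous, concave, increasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. We write $[u]_\omega=\sup_{x\ne y}|u(x)-u(y)|/\omega(|x-y|)$ and $\|u\|_{C^\omega}=\|u\|_{L^\infty}+[u]_\omega$. For $p,q\in[1,\infty)$ set
\[
\theta:=p\Big(\frac1p+\frac{d-1}{dq}-1\Big).
\]
We say that $(p,q,\omega)$ satisfies \emph{condition} (N) if one of the following holds:
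\begin{align}
&\theta>0&&\text{and}\quad\int_0^{1/2}\Big(\frac r{\omega(r)}\Big)^\theta\,\frac{dr}r<\infty,\tag{N1}\label{N1}\\
&(p,q)=(d,1)&&\text{and}\quad\int_0^{1/2}\frac{\log(1/\omega(r))}{(\log(1/r))^{2-1/d}}\,\frac{dr}r<\infty.\tag{N2}\label{N2}
\end{align}

\begin{theorem}[The sharp modulus of continuity]\label{thm:main}
Let $p,q\in[1,\infty)$ and let $\omega$ be a modulus.
\begin{enumerate}[(a)]
\item Suppose that {\rm(N)} holds. For every $\e>0$ and every $\bar\rho\in C^\infty(\T^d)$ with zero mean, \eqref{eq:CE} has a weak solution
\[
\rho\in C([0,1];L^q(\T^d)),\qquad u\in C([0,1];W^{1,p}\cap C^\omega(\T^d))
\]
such that $\rho(0)=0$, $\rho(1)=\bar\rho$, $\rho$ is bounded from below, and
\begin{equation}\label{eq:small}
\max_t\big(\|u(t)\|_{W^{1,p}}+\|u(t)\|_{C^\omega}\big)\le\e.
\end{equation}
\item Suppose that {\rm(N)} fails and $p>1$. Let $u$ be a Borel divergence-free field with $\int_0^1(\|u(t)\|_{W^{1,p}}+\|u(t)\|_{C^\omega})\,dt<\infty$. Then the only weak solution $\rho\in L^\infty(0,1;L^q(\T^d))$ of \eqref{eq:CE} with zero initial datum is $\rho=0$.
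\end{enumerate}
\end{theorem}

Part (b) has no sign assumption, while adding a constant to $\rho$ in (a) gives two nonnegative solutions with the same datum. Thus signed and nonnegative solutions have the same threshold. For integrable densities the theorem gives the following picture.
\begin{itemize}
\item If $1<p<d$ and $\omega(r)=r\log^a(1/r)$ near $0$, uniqueness holds exactly when $a\le d/(d-p)$. For $L^q$ densities and $\theta>0$ the bound is $a\le1/\theta$.
\item If $p=d$ and $\omega(r)=\exp(-\log^b(1/r))$ near $0$, with $0<b\le1$, uniqueness holds exactly when $b\ge1-1/d$. In particular it holds for H\"older continuous $W^{1,d}$ fields.
\end{itemize}
Either case contains \cite[Theorem 1.1]{MS}. For $p=1$ we prove only the non-uniqueness statement, and we do not know whether \eqref{N1} is necessary there.

\medskip

Sobolev regularity and continuity are each well understood when they are assumed separately. DiPerna and Lions \cite{DL} proved uniqueness for $1/p+1/q\le1$. The first counterexamples with incompressible Sobolev fields are those of \cite{MS0,MS}. Modena and Sattig \cite{MSa} extended them to $1/p+1/q>1+1/d$, with continuous fields when $q=1$. Kumar \cite{K} gave an explicit construction of non-unique trajectories for $p<d$. Bru\`e, Colombo and Kumar \cite{BCK} then reached the whole range $\theta>0$, with H\"older continuous fields when $q=1$.

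On the positive side, uniqueness of nonnegative solutions was proved by Caravenna and Crippa \cite{CC} for $p>d$, and by Bru\`e, Colombo and De Lellis \cite{BCD} for $\theta<0$. Very recently Colombo and Sorella \cite{CS} and Huysmans \cite{H} proved uniqueness of signed solutions for $\theta\le0$, $(p,q)\ne(d,1)$, with no continuity assumption. In that range part (b) is a special case of their results. A counterexample at $(d,1)$, with no assertion on the continuity of the field, is announced in \cite[Remark 1.2]{CS} and conjectured in \cite[Conjecture 1.4]{H}.

If only a modulus is prescribed, the threshold is Osgood's condition $\int_0dr/\omega(r)=\infty$. Uniqueness of signed solutions is due to Ambrosio and Bernard \cite{AB}. Sharpness for incompressible fields is due to Colombo and Kumar \cite{CK}; see also \cite{LLT} for bounded densities. Sums of an Osgood field and a Sobolev field are treated in \cite{LL,DF}.

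Theorem \ref{thm:main} concerns the \emph{intersection} of the two classes. Since $\theta<1$, and Osgood's condition corresponds to $\theta=1$, two assumptions that are each insufficient for uniqueness can be sufficient together. Part (b) proves this in the ranges $\theta>0$ and $(p,q)=(d,1)$, and part (a) shows that the gain cannot be improved. To our knowledge both thresholds are new, even for nonnegative solutions.

\section{Comments on the proof}

This section is informal and is not used later. Throughout the paper
\begin{equation}\label{eq:exp}
g(r):=\frac{\omega(r)}r,\qquad \beta:=p\Big(1-\frac1q\Big),\qquad \nu:=\frac p{dq}.
\end{equation}
The function $g$ is nonincreasing, and
\begin{equation}\label{eq:id}
\theta=1-\beta-\nu,\qquad (d-1)(1-\beta)=p-1+d\theta.
\end{equation}

\subsection{The origin of the threshold}
As in \cite{K,BCK}, mass is carried from infinitesimal scales to large ones inside small translating cubes. Suppose that the mass of a cell of side $r$ sits in a cube of side $r/\lambda$. Moving this cube across the cell with velocity gradient $G\approx g(r)$ takes time $\lambda/G$. Per unit mass, this adds $\lambda^{d(q-1)+1}/G$ to $\iint\rho^q$ and $G^{p-1}\lambda^{1-d}$ to $\iint|\nabla u|^p$. The two costs agree for $\lambda=G^\nu$, and then both equal $G^{-\theta}$. Every dyadic scale must be crossed, which leads to $\sum_kg(2^{-k})^{-\theta}$. For $(p,q)=(d,1)$ one uses instead that points have zero $W^{1,d}$ capacity.

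\subsection{First issue}
To reach the threshold, $\lambda$ must stay essentially constant over many scales. The cubes must therefore be packed with tiny relative gaps $\e$. Pulling them apart rigidly with an incompressible field of unit gradient takes time about $1/\e$, which is too slow. We separate them in time $\log(1/\e)$ by pinching, pulling, and undoing the pinch. Pinching is familiar from \cite{ACM}. A related obstruction is overcome in \cite{CK} by a different method, in which many scales move at once.

\subsection{Second issue}
The density must stay in $L^q$. Following an idea of \cite{BCK}, we use a recursion in which different cells move at different times. Here the delay of a cell is its position in a space-filling order. This turns bounds integrated in time into uniform bounds, with no loss.

\subsection{Third issue}
Signed solutions are carried by curves that may run both forward and backward in time \cite{AB,CC}, so Gr\"onwall's lemma does not apply. We use space-time distances adapted to the flow, in the spirit of \cite{CC}, with one distance for each mollification of $u$. A geodesic meets each time slice in a set of one-dimensional size, and this allows us to compare consecutive distances. The gain of one dimension plays the role of the packing argument in \cite{CS} and of the selection of radii in \cite{H}.

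\section{Technical tools}

Functions on $\T^d$ are identified with periodic functions on $\R^d$. Constants $C,c>0$ depend only on $d,p,q,\omega$. The centre of a cube $Q$ is $c_Q$, and $\varsigma$ ranges over $\{-1,1\}^d$. The norm $\|\cdot\|$ on matrices is the operator norm for $|x|_\infty$.

\subsection{Moduli of continuity}
Put $h(m):=\log_2(1/\omega(2^{-m}))$. By monotonicity, the integrals in \eqref{N1} and \eqref{N2} are finite if and only if, respectively,
\begin{equation}\label{eq:series}
\sum_kg(2^{-k})^{-\theta}<\infty,\qquad \sum_mh(m)\,m^{-2+1/d}<\infty.
\end{equation}
Treating the cases $|x-y|\le\ell$ and $|x-y|>\ell$ separately gives
\begin{equation}\label{eq:interp}
[v]_\omega\le\frac{2\|v\|_{L^\infty}+\ell\|\nabla v\|_{L^\infty}}{\omega(\ell)}\qquad\text{for all }\ell>0.
\end{equation}
If at most one of the fields $v_i$ is nonzero at each point, then
\begin{equation}\label{eq:disjoint}
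\Big[\sum_iv_i\Big]_\omega\le2\sup_i[v_i]_\omega.
\end{equation}

\subsection{Translating and cutting cubes}
Each motion below can be made to start and stop smoothly, by a change of time that at most doubles its duration and does not increase its speed. We do this without further comment. The first lemma is standard, see \cite{BCD,K}.

\begin{lemma}\label{l:translate}
Let $e\in\R^d$ and $\ell>0$. There are smooth divergence-free fields $v$ with $|v|+\ell|\nabla v|\le C|e|$ of each of the following kinds.
\begin{enumerate}[(i)]
\item $v=e$ on $[-\ell/2,\ell/2]^d$, and $v$ is supported in $[-\ell,\ell]^d$.
\item For a given $R\ge4\ell$, $v=e$ on $B_\ell$, $v$ is supported in $\overline B_R$, and $\int|\nabla v|^d\le C|e|^d\log^{1-d}(R/\ell)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $v^i=\frac1{d-1}\sum_j\partial_j\big(\chi(x)(e^ix^j-e^jx^i)\big)$. In (i), $\chi$ is a cutoff at scale $\ell$. In (ii), $\chi$ is a fixed smooth step function of $\log(|x|/\ell)/\log(R/\ell)$. Then $|\nabla v|\le C|e|/(|x|\log(R/\ell))$ on $B_R\setminus B_\ell$, and $\nabla v=0$ elsewhere.
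\end{proof}
Centring $v$ at a moving point $z(t)$ and taking $e=\dot z(t)$ translates a cube rigidly.

\begin{lemma}[Cutting]\label{l:cut}
There is a constant $L\geq10$ with the following property. For $0<\e\le1/2$ there are $T\le C\log(1/\e)$ and a smooth divergence-free field $v$, compactly supported in $(0,T)\times(-2L,2L)^d$, with $|\nabla v|\le C$, whose flow at time $T$ acts on each cube $\{\e\le\varsigma_ix_i\le1\ \forall i\}$ as the translation by $L\varsigma$.
\end{lemma}
\begin{proof}
We first work in the plane with fields $(\partial_2\psi,-\partial_1\psi)$. We translate $S=[\e,1]\times[-1,1]$ by $Le_1$ and its mirror image by $-Le_1$. All fields will be symmetric under reflection in $\{x_1=0\}$.

\emph{Pinching.} Fix a constant $R\geq8$ and a smooth nonincreasing $\zeta$ with $\zeta=1$ on $[0,2]$, $\zeta=0$ on $[R,\infty)$ and $|s\zeta'(s)|\le1/2$. Let $\psi=x_1x_2\zeta(e^t|x|)$ for $0\le t\le2\log(1/\e)$. Then $|\nabla^2\psi|\le C$. In the variable $y=e^tx$ the trajectories solve
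\[
\dot y_1=y_1\Big(1+\zeta+\frac{y_2^2}{|y|}\zeta'\Big),\qquad
\dot y_2=y_2\Big(1-\zeta-\frac{y_1^2}{|y|}\zeta'\Big).
\]
Start in $S$. We have $\dot y_1\ge y_1/2$, so $y_1\ge1$ at the final time. As long as $y_1\le1$, the coordinate $y_2$ is constant. Afterwards $\log(|y_2|/y_1)$ has derivative $-2\zeta-|y|\zeta'\le1/2$. This derivative vanishes once $y_1\ge R$, which happens within time $2\log R$. Hence $S$ is carried into
\[
\mathcal C=\{x_1\ge\e^2,\ |x_2|\le Rx_1,\ |x|\le R\}.
\]

\emph{Pulling.} Let $L=R+2$ and $a(t)=\e^2e^t$, for the times at which $a-\e^2\in[0,L]$. Put
\[
\psi=a\,x_2\,\zeta_1\Big(\frac{x_1}{|(x_1,x_2,a)|}\Big)\zeta_2(x).
\]
Here $\zeta_1=0$ below $1/(4R)$ and $\zeta_1=1$ above $1/(2R)$. The cutoff $\zeta_2$ equals $1$ near $[0,L+R]\times[-R,R]$ and is supported in $(-1,L+R+1)\times(-R-1,R+1)$. The function $x_2\zeta_1$ is smooth and $1$-homogeneous in $(x_1,x_2,a)\ne0$, so $|\nabla^2\psi|\le C$. The field is supported in $\{x_1>0\}$ and equals $\dot ae_1$ on $\mathcal C+(a-\e^2)e_1$. It therefore translates $\mathcal C$ by $Le_1$ in time $C\log(1/\e)$. We add its mirror image.

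\emph{Unpinching.} Run the pinching field backward in time, in two copies centred at $\pm Le_1$. Their supports are disjoint, and the composition of the three motions is the desired translation.

In $\R^d$, multiply the stream functions by a cutoff in the other variables that equals $1$ on $[-1,1]^{d-2}$ and is supported in $(-2,2)^{d-2}$. This cuts the cube in the direction $e_1$, and the field is supported in $\{|x_i|\le R+1,\ i\neq1\}$. For $m=2,\dots,d$ in turn, cut in the direction $e_m$ around each centre $L\sum_{i<m}\varsigma_ie_i$. Simultaneous cuts have disjoint supports because $R+1<L$.
\end{proof}

\subsection{Mollification}\label{ss:moll}
Let $u\in W^{1,p}(\T^d)$ with $p>1$ and $[u]_\omega\le1$. For dyadic $\sigma\in(0,1]$, let $u_\sigma$ be the mollification of $u$ with an even kernel supported in $B_\sigma$, and set
\[
F_\sigma(x):=\sigma^{-d}\int_{\R^d}\frac{|\nabla u(y)|\,dy}{(1+|x-y|/\sigma)^{d+1}},\qquad F:=\sup_\sigma F_\sigma.
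\]
The maximal theorem gives $\|F\|_{L^p}\le C\|\nabla u\|_{L^p}$. From the form of the kernel,
\begin{equation}\label{eq:slow}
F_{2\sigma}\le2F_\sigma,\qquad F_\sigma(x)\le(1+a)^{d+1}F_\sigma(y)\quad\text{if }|x-y|\le a\sigma.
\end{equation}
By Poincar\'e's inequality and the bound $[u]_\omega\le1$,
\begin{equation}\label{eq:moll}
\begin{split}
\sigma|\nabla u_\sigma|+|u_\sigma-u_{2\sigma}|&\le C\sigma\min(F_\sigma,g(\sigma)),\\
|u-u_\sigma|&\le C\sigma\min(F,g(\sigma)).
\end{split}
\end{equation}
Since the kernel has zero first moments, $|u-u_\sigma|=o(\sigma)$ at the Lebesgue points of $\nabla u$. For time-dependent fields we apply all this at each time.

\section{Statement of the main propositions and proof of Theorem \ref{thm:main}}

The first proposition concentrates a nearly constant density into small cubes.

\begin{proposition}\label{p:concentrate}
Assume {\rm(N)} and let $\e>0$. There are a dyadic number $r$ and $\lambda>1$ with the following property. For every smooth diffeomorphism $\Phi$ of $\T^d$ with $\|\nabla\Phi-\mathrm{Id}\|\le1/10$, there is a weak solution of \eqref{eq:CE} with
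\[
0\le\rho\in C([0,2];L^q),\qquad u\in C([0,2];W^{1,p}\cap C^\omega),
\]
such that \eqref{eq:small} holds, $u(0)=u(2)=0$, and
\[
\rho(0)=\Phi_\#1,\qquad \rho(2)=\lambda^d\sum_Q\1_{\Phi(c_Q)+[-\frac r{2\lambda},\frac r{2\lambda}]^d}.
\]
The sum is over the dyadic cubes of $\T^d$ of side $r$.
\end{proposition}

The second one provides almost invariant cutoffs around almost every trajectory. Recall from \cite{DL} that a bounded divergence-free field in $L^1_tW^{1,p}_x$ has a flow $X$: each $X(t,\cdot)$ preserves Lebesgue measure, and $X(\cdot,z)$ is an integral curve for a.e.\ $z$. We write $D_t=\partial_t+u\cdot\nabla$ and $1/q+1/q'=1$.

\begin{proposition}\label{p:cutoff}
Assume that $p>1$, $\theta\ge0$, $g$ is unbounded and {\rm(N)} fails. Let $u$ be divergence-free on $[0,T]\times\T^d$, with $\|u(t)\|_{W^{1,p}}+\|u(t)\|_{C^\omega}\le1$ for all $t$. Then there is $H\in L^\infty(0,T;L^{q'})$ with the following property. For a.e.\ $z$ and every $\delta\in(0,1/2)$ there is a Lipschitz function $\chi:[0,T]\times\T^d\to[0,1]$ that equals $1$ near the graph of $X(\cdot,z)$, vanishes where $\dist(x,X(t,z))\ge\delta$, and satisfies $|D_t\chi|\le\delta H$ a.e.
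\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming the two propositions]
(a) Take $r,\lambda$ from Proposition \ref{p:concentrate}, applied with $\e/4$. For large $K$, Moser's construction \cite{Mo} gives $\Phi_0$ with $(\Phi_0)_\#1=1+\bar\rho/K$: it is the time-one flow of $-\nabla\Delta^{-1}\bar\rho/(K+t\bar\rho)$. As $K\to\infty$, $\Phi_0$ tends to the identity in $C^1$. By Lemma \ref{l:translate}(i) there is a volume-preserving diffeomorphism $\Psi$, also tending to the identity in $C^1$, with $\Psi(c_Q)=\Phi_0^{-1}(c_Q)$ for all cubes $Q$ of side $r$. For large $K$ the map $\Phi=\Phi_0\circ\Psi$ is admissible in Proposition \ref{p:concentrate}, and it fixes every $c_Q$.

The solutions for the identity and for $\Phi$ thus have the same final density. Follow the first by the time reversal of the second, and rescale $[0,4]$ to $[0,1]$. We obtain a solution $\tilde\rho\ge0$ that goes from $1$ to $1+\bar\rho/K$. Set $\rho=K(\tilde\rho-1)$.

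(b) We first reduce to the setting of Proposition \ref{p:cutoff}. If $\theta<0$ and $q>1$, lower $p$ until $\theta=0$; the new $p$ is still larger than $1$. If $q=1$ and $p>d$, use Morrey's inequality to pass to $p=d$ and a H\"older modulus. If $g$ is bounded, replace $\omega$ by a modulus equal to $r\log(1/r)$ near $0$. In each case (N) still fails. The change of time $d\tau=(1+\|u(t)\|_{W^{1,p}}+\|u(t)\|_{C^\omega})\,dt$ gives the normalization of $u$ and preserves the class $L^\infty_tL^q_x$.

For a.e.\ $t_1$ we have $\rho(t_1)\in L^1$ and, for all Lipschitz $\chi$,
\begin{equation}\label{eq:weak}
\int_{\T^d}\rho(t_1)\chi(t_1)\,dx=\int_0^{t_1}\!\!\int_{\T^d}\rho\,D_t\chi\,dx\,dt.
\end{equation}
Let $E$ be a compact set of points $X(t_1,z)$, with $z$ as in Proposition \ref{p:cutoff}. By compactness, the maximum $\chi$ of finitely many of the cutoffs satisfies $\1_E\le\chi(t_1)\le\1_{\{\dist(\cdot,E)\le\delta\}}$. It still satisfies $|D_t\chi|\le\delta H$ a.e. Since $\rho H\in L^1$, letting $\delta\to0$ in \eqref{eq:weak} gives $\int_E\rho(t_1)=0$. The points $X(t_1,z)$ fill a set of full measure, so $\rho(t_1)=0$.
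\end{proof}

\section{The building blocks}

In this section and the next we assume (N). We fix a large constant $A=A(d)\ge16$.

A \emph{placement of ratio} $\mu\ge1$ of a dyadic cube $Q$ is a smooth map $\alpha:Q\to\R^d$ with $\|\mu\nabla\alpha-\mathrm{Id}\|\le1/10$. It is injective, and $\alpha_\#\1_Q\le C\mu^d$. Let $P\subset Q$ be a dyadic cube of side $\mu R$, and let $P_\varsigma$ be its $2^d$ dyadic children. Then
\begin{equation}\label{eq:room}
\alpha(P)\supset\alpha(c_P)+\big[-\tfrac9{20}R,\tfrac9{20}R\big]^d,\qquad
\big|\alpha(c_{P_\varsigma})-\alpha(c_P)-\tfrac R4\varsigma\big|_\infty\le\tfrac R{40}.
\end{equation}

\begin{lemma}\label{l:block}
There are strictly increasing integers $k_n$ and positive numbers $\lambda_n,t_n,\delta_n$, defined for large $n$, with the following properties. Put
\[
r_n=2^{-k_n},\qquad \Lambda_n=\lambda_{n+1}^{d(q-1)},\qquad \pi_n=t_n+2^nr_n^d,
\]
and let $\mathcal Q_n$ be the family of dyadic cubes of $\T^d$ of side $r_n$. Then
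\begin{equation}\label{eq:param}
\lambda_n\ge16^n,\qquad\lambda_{n+1}\ge A\lambda_n,\qquad\delta_n\to0,\qquad\sum_n\Lambda_n\pi_n<\infty.
\end{equation}
Moreover there are points $z_{Q'}\in\R^d$, $Q'\in\mathcal Q_{n+1}$, such that the following holds. For every placement $\alpha$ of a cube $Q\in\mathcal Q_n$ with ratio $\mu\le\lambda_n$, there is a smooth divergence-free field $v$, compactly supported in $(0,t_n\mu^{-1/2})\times\operatorname{int}\alpha(Q)$, such that:
\begin{enumerate}[(i)]
\item for every $Q'\in\mathcal Q_{n+1}$ contained in $Q$, the final flow map acts on the cube of side $b=r_{n+1}/\lambda_{n+1}$ centred at $\alpha(c_Q)+z_{Q'}$ as the translation that takes this centre to $\alpha(c_{Q'})$;
\item $[v(t)]_\omega\le\delta_n$ and $\int|\nabla v(t)|^p\le C\Lambda_nr_n^d$ for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof under \eqref{N1}]
Let $\lambda_n=A^n$, $G_n=\lambda_{n+1}^{1/\nu}$ and $\kappa(G)=\min\{k\ge0:g(2^{-k})\ge G\}$. For every $M\ge1$, exchanging the order of summation gives
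\[
\sum_nG_n^{-\theta}\kappa(MG_n)\le CM^\theta\sum_kg(2^{-k})^{-\theta}<\infty.
\]
By a diagonal argument, the left-hand side remains finite when $M$ is replaced by a suitable sequence $M_n\uparrow\infty$. Set $k_n=\kappa(M_nG_n)+n^2$ and $N_n=k_{n+1}-k_n$. As $G_{n+1}/G_n$ is constant,
\begin{equation}\label{eq:Nn}
g(r_n)\ge M_nG_n,\qquad\sum_nN_nG_n^{-\theta}<\infty.
\end{equation}
In particular $\log(2N_n)\le Cn\le C\lambda_{n+1}^{1/2}$.

Let $\e=1/(2N_n)$ and, for $k_n\le m\le k_{n+1}$, let
\[
\ell_m=(1-\e)^{m-k_{n+1}}\,\frac{2^{-m}}{\lambda_{n+1}}\in\Big[\frac{2^{-m}}{\lambda_{n+1}},\frac{2^{1-m}}{\lambda_{n+1}}\Big].
\]
Then $\ell_{m+1}=(1-\e)\ell_m/2$ and $\ell_{k_{n+1}}=b$. To each dyadic $P\subset Q$ of side $2^{-m}$ we assign a cube of side $\ell_m$, called its box. The box of $Q$ is centred at $0$, and the box of $P_\varsigma$ sits in the corner $\varsigma$ of the box of $P$. Let $z_{Q'}$ be the centre of the box of $Q'$.

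Translate this arrangement by $\alpha(c_Q)$, and proceed in $N_n$ steps. At the start of step $m$, the box of each $P$ of side $2^{-m}$ is centred at $\alpha(c_P)$. Put $R=2^{-m}/\mu$, so that $\ell_m\le2R/A$. For all these $P$ at once, apply Lemma \ref{l:cut} to the box, rescaled in space by $\ell_m/2$ and accelerated by the factor $G_n$. Then use Lemma \ref{l:translate}(i) to move the box of each $P_\varsigma$ along a segment to $\alpha(c_{P_\varsigma})$, with speed at most $G_n\ell_m$.

Along this segment, each coordinate relative to $\alpha(c_P)$ has sign $\varsigma_i$ and absolute value between $L\ell_m/2$ and $3R/10$. This follows from \eqref{eq:room} for $A$ large. So the fields that move different boxes have disjoint supports, and all supports lie in the interior of $\alpha(P)$. This proves (i).

The total time is at most
\[
\frac{CN_n}{G_n}\Big(\log(2N_n)+\frac{\lambda_{n+1}}\mu\Big)\le t_n\mu^{-1/2},\qquad\text{where }t_n:=\frac{C'N_n\lambda_{n+1}}{G_n}.
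\]
By \eqref{eq:exp} and \eqref{eq:id}, $\Lambda_nt_n=C'N_nG_n^{-\theta}$. So \eqref{eq:param} follows from \eqref{eq:Nn} and $k_n\ge n^2$, once we set $\delta_n=C/M_n$. At each time $|\nabla v|\le CG_n$ and $|v|\le CG_nr_n$, so $[v]_\omega\le\delta_n$ by \eqref{eq:interp} and \eqref{eq:Nn}. Finally, the support of $v(t)$ has measure at most $Cr_n^d\lambda_{n+1}^{-d}$, and $G_n^p=\lambda_{n+1}^{dq}$. This gives (ii).
\end{proof}

\begin{proof}[Proof under \eqref{N2}]
Now $\Lambda_n=1$, and we take $k_n=n$. Let $m_n$ be the largest integer $m\geq1$ with $h(m)+\log_2m\le n/2$. If $m_n\le m$, then $n<2h(m+1)+2\log_2(m+1)$. Summation by parts and \eqref{eq:series} therefore give
\[
\sum_nm_n^{-1+1/d}<\infty.
\]
Since $m_n$ is nondecreasing, it follows that $m_n/n\to\infty$. Set $\lambda_n=A^n2^{m_n/2}$. For large $n$, $\log\lambda_{n+1}$ is comparable to $m_{n+1}$ and $b\ge2^{-m_{n+1}}$. Hence
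\begin{equation}\label{eq:omegab}
\omega(b)\ge2^{-(n+1)/2}m_{n+1}.
\end{equation}

Put $\ell=\sqrt d\,b$, $R=r_n/\mu$ and $z_{Q_\varsigma}=10\ell\varsigma$. For $A$ large, $10\ell\le R/10$. Parametrize the segment from $\alpha(c_Q)+z_{Q_\varsigma}$ to $\alpha(c_{Q_\varsigma})$ affinely by $\xi\in[10\ell,R/5]$. By \eqref{eq:room}, each coordinate relative to $\alpha(c_Q)$ has sign $\varsigma_i$ and absolute value in $[\xi,3R/10]$. Move along the $2^d$ segments with
\[
\dot\xi=r_n\log^{1-1/d}(\xi/\ell),
\]
using Lemma \ref{l:translate}(ii) with radii $\ell$ and $\xi/2$. The supports are disjoint and lie in the interior of $\alpha(Q)$, and $\int|\nabla v|^d\le Cr_n^d$. Also $|v|+b|\nabla v|\le Cr_nm_{n+1}$, so \eqref{eq:interp} and \eqref{eq:omegab} give $[v]_\omega\le C2^{-n/2}=:\delta_n$. The time needed is
\[
\frac1{r_n}\int_{10\ell}^{R/5}\frac{d\xi}{\log^{1-1/d}(\xi/\ell)}\le\frac C{\mu\log^{1-1/d}(\lambda_{n+1}/\mu)}\le\frac C{\mu^{1/2}\,m_{n+1}^{1-1/d}}.
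\]
The last step uses $\log\lambda_{n+1}\le C\mu^{1/2}\log(\lambda_{n+1}/\mu)$. We take $t_n=C'm_{n+1}^{-1+1/d}$. Then \eqref{eq:param} holds because $d\ge2$.
\end{proof}

\section{Proof of Proposition \ref{p:concentrate}}

Let $n_0$ be large. We prove the proposition with $r=r_{n_0}$ and $\lambda=\lambda_{n_0}$.

\subsection{The tree of moves}
The \emph{contraction} of a placement $\alpha$ of $Q\in\mathcal Q_n$ is the placement
\[
\alpha^\flat(x)=\alpha(c_Q)+(x-c_Q)/\lambda_n.
\]
A \emph{move of generation $n$} is a triple $(Q,\alpha,\alpha')$ in which $Q\in\mathcal Q_n$, one of $\alpha,\alpha'$ is a placement of ratio $\mu\le\lambda_n/A$, and the other is its contraction. We call $\mu$ the \emph{ratio} of the move, $r_n^d$ its \emph{mass}, and $\alpha(Q)\cup\alpha'(Q)$ its \emph{region}. By \eqref{eq:room}, the region is the image of the placement of ratio $\mu$.

The task of a move is to turn $\alpha_\#\1_Q$ into $\alpha'_\#\1_Q$. It does so in three phases, in which $Q'$ ranges over the cubes of $\mathcal Q_{n+1}$ contained in $Q$.
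\begin{enumerate}
\item Perform the moves $(Q',\alpha|_{Q'},(\alpha|_{Q'})^\flat)$.
\item Run the field of Lemma \ref{l:block} for $\alpha$ backward in time, and then run the one for $\alpha'$ forward. Since $\alpha(c_Q)=\alpha'(c_Q)$, this carries $(\alpha|_{Q'})^\flat$ to $(\alpha'|_{Q'})^\flat$. We allot the time $2t_n\mu^{-1/2}$ to this phase.
\item Perform the moves $(Q',(\alpha'|_{Q'})^\flat,\alpha'|_{Q'})$.
\end{enumerate}
The moves in phases (1) and (3) are the \emph{children} of the given move. Within one phase, their regions have disjoint interiors and lie in the region of the parent.

Start from the roots $(Q,\Phi|_Q,(\Phi|_Q)^\flat)$, $Q\in\mathcal Q_{n_0}$. The moves of generation $n$ are labelled by pairs $(Q,\wi)$ with $Q\in\mathcal Q_n$ and $\wi\in\{0,1\}^{n-n_0}$. The word $\wi$ records the choices of phase (1) or (3). The ratio $\mu_\wi$ depends only on $\wi$, and $\{\mu_{\wi0},\mu_{\wi1}\}=\{\mu_\wi,\lambda_n\}$. Therefore, in every generation,
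\begin{equation}\label{eq:words}
\sum_\wi\mu_\wi^{-1/2}\le1+\sum_{j\ge n_0}2^{j-n_0}\lambda_j^{-1/2}\le2.
\end{equation}

\subsection{The schedule}
Assign to each word $\wi$ of generation $n$ the weight $2r_n^d+2t_n\mu_\wi^{-1/2}$. Let $T_\wi$ be the sum of the weights of all words that begin with $\wi$. By \eqref{eq:words},
\begin{equation}\label{eq:T}
\begin{gathered}
T_\wi=(T_{\wi0}+r_n^d)+2t_n\mu_\wi^{-1/2}+(T_{\wi1}+r_n^d),\\
\sum_{\wi\text{ of generation }n}T_\wi\le4\sum_{j\ge n}\pi_j.
\end{gathered}
\end{equation}
In particular $T_\emptyset\le1$ for large $n_0$. Choose numbers $o(Q)$ such that the intervals $[o(Q),o(Q)+r_n^d)$, $Q\in\mathcal Q_n$, partition $[0,1)$ and are nested in the same way as the cubes.

The move $(Q,\wi)$ receives a time window of length $T_\wi$, divided into three phases with the lengths displayed in \eqref{eq:T}. The window of a root starts at time $o(Q)$. The window of a child $Q'$ starts $o(Q')-o(Q)\in[0,r_n^d)$ after the beginning of its phase, so it fits inside that phase. By induction, the window of $(Q,\wi)$ starts at $s_\wi+o(Q)$, with $s_\wi$ independent of $Q$. Hence, for fixed $t$ and $\wi$ and any interval $I$, the moves $(Q,\wi)$ with $t-s_\wi-o(Q)\in I$ have total mass at most $|I|+r_n^d$.

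Call a move \emph{active} at time $t$ if $t$ lies in its window. Call it \emph{exposed} if, in addition, $t$ lies in phase (2) or within $r_n^d$ of an endpoint of phase (1) or (3). If a move is active and not exposed, then all its children in the current phase are active. The exposed times form at most three intervals, of total length at most $4r_n^d+2t_n\mu_\wi^{-1/2}$. By \eqref{eq:words} and \eqref{eq:T}, at every time the moves of generation $n$ satisfy
\begin{equation}\label{eq:mass}
\text{exposed mass}\le7\pi_n,\qquad\text{active mass}\le5\sum_{j\ge n}\pi_j.
\end{equation}

\subsection{Approximate solutions and their limit}
For $n\ge n_0$, let $u^n$ be the sum of the fields of phase (2) of all moves of generation less than $n$. It is smooth and divergence-free, it vanishes at $t=0$ and $t=2$, and $u^{n_0}=0$.

To define $\rho^n$, give a move $(Q,\alpha,\alpha')$ the density $\alpha_\#\1_Q$ before its window and $\alpha'_\#\1_Q$ after it. During the window, a move of generation $n$ interpolates linearly in time between these two. A move of lower generation has the sum of the densities of its current children in phases (1) and (3), and its density is transported by its own field in phase (2). Let $\rho^n$ be the sum of the densities of the roots. It is nonnegative, belongs to $C([0,2];L^q)$, and has the required values at $t=0$ and $t=2$.

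By the nesting of the regions, each field of phase (2) meets only the mass of its own move, and simultaneous fields have disjoint supports. Thus
\[
\partial_t\rho^n+\dv(\rho^nu^n)=\sum_{\text{moves of generation }n}\frac{\1_{\text{window}}(t)}{T_\wi}\big(\alpha'_\#\1_Q-\alpha_\#\1_Q\big).
\]
Since $|\alpha-\alpha'|\le Cr_n/\mu_\wi$, by \eqref{eq:words} the right-hand side tested with $\phi$ is at most $Cr_n\|\nabla\phi\|_{L^\infty}$ in absolute value. So it tends to $0$ in distributions.

Let $n'>n$. The densities $\rho^{n'}(t)$ and $\rho^n(t)$ differ only in the regions of the active moves of generation $n$, where $\rho^n\le C\lambda_n^d$. In these regions $\rho^{n'}(t)$ is a sum of parts with essentially disjoint supports. Each part belongs either to an exposed move of some generation $j\in[n,n')$, and is bounded by $C\lambda_{j+1}^d$, or to an active move of generation $n'$, and is bounded by $C\lambda_{n'}^d$. As $\Lambda_j$ is nondecreasing, \eqref{eq:mass} gives
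\[
\|\rho^{n'}(t)-\rho^n(t)\|_{L^q}^q\le C\sum_{j\ge n}\Lambda_j\pi_j.
\]
In the same way, Lemma \ref{l:block}(ii), \eqref{eq:disjoint} and \eqref{eq:mass} give
\[
\|\nabla(u^{n'}-u^n)(t)\|_{L^p}^p\le C\sum_{j\ge n}\Lambda_j\pi_j,\qquad
\|(u^{n'}-u^n)(t)\|_{C^\omega}\le C\sup_{j\ge n}\delta_j.
\]
The last bound includes the sup norm, because each field vanishes on the boundary of its region.

By \eqref{eq:param}, $\rho^n$ converges in $C_tL^q$ and $u^n$ converges in $C_t(W^{1,p}\cap C^\omega)$. The limit solves \eqref{eq:CE}. Taking $n=n_0$ in the last display shows that \eqref{eq:small} holds when $n_0$ is large, independently of $\Phi$. \qed

\section{The space-time distances}

In this section and the next we work under the assumptions of Proposition \ref{p:cutoff}. By \eqref{eq:id}, $0\le\beta<1$ and $0<\nu\le1$, and $\nu=1$ only if $(p,q)=(d,1)$. The letters $r,\sigma$ denote dyadic numbers in $(0,1]$. With the notation of Section \ref{ss:moll}, we set
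\[
H:=1+F^\beta\in L^\infty(0,T;L^{q'}).
\]

\subsection{Choice of the parameters}
Let $J=J(r)$ be the least integer $J\ge1$ with
\[
g(r2^{-\nu J})\le2^J,\qquad\text{that is,}\qquad\omega(r2^{-\nu J})\le r2^{(1-\nu)J}.
\]
Since $2^{J}\ge g(r)$, we have $J(r)\to\infty$ as $r\to0$. Let $s=s(r)\le r$ be the dyadic number in $[r2^{-\nu J},2r2^{-\nu J})$. Then $g(\sigma)\le2^J$ for $\sigma\ge s$.

For $1\le j\le J$ and a small constant $\e_0$, to be fixed later, define
\[
\begin{aligned}
w_J&=2^{-\theta J},&\e_{j,J}&=\e_0\,2^{-\theta(J-j)/2}&&\text{if }\theta>0,\\
w_J&=J^{-1+1/d},&\e_{j,J}&=\e_0\,J^{-1/4}j^{-3/4}&&\text{if }\theta=0.
\end{aligned}
\]
In both cases $w_J$ and $w_J/\e_{j,J}$ decrease to $0$ as $J\to\infty$, and
\begin{equation}\label{eq:weights}
\begin{gathered}
\sum_{j=1}^J\e_{j,J}\le C\e_0,\qquad w_J\le2^{-\theta J},\\
\frac{w_j}{\e_{j,j}}\le\frac j{\e_0},\qquad w_j^d\,\e_{j,j}^{1-d}\le\e_0^{1-d}2^{-d\theta j}.
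\end{gathered}
\end{equation}

\begin{lemma}\label{l:diverge}
$\sum_rw_{J(r)}=\infty$.
\end{lemma}
\begin{proof}
The sum equals $\sum_J(w_J-w_{J+1})K_J$, where $K_J=\#\{r:J(r)\le J\}$.

If $\theta>0$, let $\kappa_J=\#\{k\ge0:g(2^{-k})\le2^J\}$. Since $\nu\le1$, we have $K_J\ge\kappa_J-J$. The first series in \eqref{eq:series} diverges, so $\sum_J2^{-\theta J}\kappa_J=\infty$.

If $(p,q)=(d,1)$, then $J(2^{-k})\le J$ whenever $0\le k\le h(J)$. So $K_J\ge h(J)$. Moreover $w_J-w_{J+1}\ge cJ^{-2+1/d}$, and the second series in \eqref{eq:series} diverges.

In the remaining case $\theta=0$ and $\nu<1$. Then $J(2^{-k})\le C(k+1)$, and $\sum_kk^{-1+1/d}=\infty$.
\end{proof}

\subsection{Definition of the distances}
Fix $r$ and put $V=r/w_J$. For $s\le\sigma\le r$ define
\[
f_\sigma=\min(F_\sigma,2^J),\qquad
H_\sigma(t,x)=\min_{|y-x|\le2\sigma}\Big(1+\max_{s\le\sigma'\le r}f_{\sigma'}(t,y)^\beta\Big).
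\]
These functions are bounded, and continuous in $x$, and $H_\sigma\le H$. The function $f_\sigma$ inherits \eqref{eq:slow}, and \eqref{eq:moll} gives
\begin{equation}\label{eq:f}
\sigma|\nabla u_\sigma|+|u_\sigma-u_{2\sigma}|\le C\sigma f_\sigma.
\end{equation}
If $|x-y|\le2\sigma$, then
\begin{equation}\label{eq:H}
H_{2\sigma}(t,y)\le H_\sigma(t,x),\qquad 1+f_\sigma(t,y)^\beta\le CH_\sigma(t,x),
\end{equation}
where the first inequality is for $\sigma\le r/2$.

A \emph{$\sigma$-path} in $[0,T]\times\R^d$ is a finite concatenation of jumps and flights. A \emph{jump} is a segment contained in a time slice, and it has its Euclidean length. A \emph{flight} is an arc of a trajectory of $u_\sigma$, run forward or backward in time, and its length is
\[
\int(VH_\sigma+\sigma f_\sigma)\,|dt|.
\]
Let $\mathsf d_\sigma$ be the associated distance.

Fix an integral curve $\gamma$ of $u$, lifted to $\R^d$, and set
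\[
\mathcal I=\{|x-\gamma(t)|\le r\},\qquad\mathcal O=\{|x-\gamma(t)|\ge2r\},\qquad\mathcal L_\sigma=\mathsf d_\sigma(\mathcal I,\mathcal O).
\]
A single jump shows that $\mathcal L_\sigma\le r$. In computing $\mathcal L_\sigma$ we may restrict to paths in the closed annulus $r\le|x-\gamma(t)|\le2r$. Our aim is a lower bound for $\mathcal L_s$.

\subsection{Estimates on the distances}
We start from the coarsest scale.

\begin{lemma}\label{l:coarse}
If $e_r:=\int_0^T|u-u_r|(t,\gamma(t))\,dt\le r/4$, then $\mathcal L_r\ge c_0r$, for a constant $c_0>0$.
\end{lemma}
\begin{proof}
The curve $\tilde\gamma(t)=\gamma(0)+\int_0^tu_r(\tau,\gamma(\tau))\,d\tau$ stays within $r/4$ of $\gamma$. Along a path that crosses the annulus, $|x-\tilde\gamma(t)|$ therefore changes by at least $r/2$. On a jump it changes by at most the length of the jump. On a flight its rate of change is at most $|u_r(t,x)-u_r(t,\gamma(t))|\le Crf_r(t,x)$, by \eqref{eq:f} and \eqref{eq:slow}.
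\end{proof}

To pass from one scale to the next we introduce, for $j\ge1$,
\[
\Omega_j(t)=\{x:F(t,x)>2^{j-d-2}\},\qquad\Delta_j(t,x)=\dist(x,\R^d\setminus\Omega_j(t)),
\]
with $\Delta_j^{1-d}=0$ if $\Delta_j=\infty$. We also put
\[
a_j=2^j\big|\{t:\gamma(t)\in\Omega_j(t)\}\big|,\qquad
b_{\sigma,j}=2^j\int_0^T\!\!\int_{B_{5r}(\gamma(t))}\Delta_j^{1-d}\,\1_{\{\Delta_j\ge\sigma/2\}}\,dx\,dt.
\]

\begin{lemma}\label{l:step}
For $s\le\sigma\le r/2$,
\[
\mathcal L_{2\sigma}\le\mathcal L_\sigma+C\sigma w_J+C\sum_{j=1}^J\min\big\{\sigma2^{j(1-\beta)}w_J,\ ra_j+b_{\sigma,j}\big\}.
\]
\end{lemma}

\begin{proof}
Let $0<\delta\le\sigma$. Take a $\sigma$-path in the annulus from $\mathcal I$ to $\mathcal O$, of length at most $\mathcal L_\sigma+\delta\le2r$. Cut it into consecutive pieces of length $c_1\sigma$, the last one possibly shorter, where $c_1$ is a small constant. Suppose that the $i$-th piece goes from $(t_i,x_i)$ to $(t_i',x_i')$, covers the time interval $I_i$, and has jumps of total length $\ell_i$. Let $Z_i$ be the trajectory of $u_\sigma$ through $(t_i,x_i)$, and set
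\[
m_i=\int_{I_i}f_\sigma(t,Z_i(t))\,dt.
\]

\emph{1. Each piece stays within $\sigma$ of $Z_i$.} Along the piece, $\int f_\sigma|dt|\le c_1$. As long as $|x-Z_i(t)|\le\sigma$, the rate of change of this distance on a flight is at most $Cf_\sigma(t,x)|x-Z_i(t)|$. Gr\"onwall's lemma gives $|x-Z_i(t)|\le e^{Cc_1}c_1\sigma<\sigma$, and the claim follows by continuity. The flights of the piece cover almost every time in $I_i$. Hence \eqref{eq:slow} and \eqref{eq:H} give
\begin{equation}\label{eq:time}
m_i\le Cc_1,\qquad\sum_i\int_{I_i}\big(1+f_\sigma(t,Z_i(t))^\beta\big)\,dt\le\frac{Cr}V=Cw_J.
\end{equation}

\emph{2. Replacing a piece.} A trajectory of $u_\sigma$ that is within $\sigma$ of $Z_i$ at one time of $I_i$ stays within $e^{Cm_i}\sigma\le2\sigma$ of it on all of $I_i$. So, for $t\in I_i$, the flow map of $u_\sigma$ from time $t$ to time $t_i'$ is $e^{Cm_i}$-Lipschitz on $B_\sigma(Z_i(t))$. Apply this map to the running point of the piece. The image does not move during flights, and it goes from $Z_i(t_i')$ to $x_i'$. Therefore
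\[
|x_i'-Z_i(t_i')|\le e^{Cm_i}\ell_i\le\ell_i+C\sigma m_i.
\]
Let $Z_i'$ be the trajectory of $u_{2\sigma}$ through $(t_i,x_i)$. By \eqref{eq:f} and continuity, $|Z_i'-Z_i|\le C\sigma m_i\le\sigma$ on $I_i$.

Replace the piece by the flight along $Z_i'$ from $t_i$ to $t_i'$, followed by a jump to $x_i'$. The new jump has length at most $\ell_i+C\sigma m_i$. At each time of the new flight, $Z_i'$ is within $2\sigma$ of the old flights. By \eqref{eq:H}, the integral of $VH_{2\sigma}$ over the new flight is thus at most the integral of $VH_\sigma$ over the old ones. The integral of $2\sigma f_{2\sigma}$ over it is at most $C\sigma m_i$. Summing over the pieces,
\begin{equation}\label{eq:replace}
\mathcal L_{2\sigma}\le\mathcal L_\sigma+\delta+C\sigma\sum_im_i.
\end{equation}

\emph{3. Time slices are one-dimensional.} We claim that for every $t$ and every ball $B$ of radius $R\ge\sigma/2$,
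\begin{equation}\label{eq:frostman}
\#\{i:t\in I_i,\ Z_i(t)\in B\}\le CR/\sigma.
\end{equation}
Indeed, if $i<i'$ are both counted, the two pieces contain points at time $t$ whose distance is at most $2R+2\sigma$. The part of the path between these points can be replaced by one jump. Almost minimality gives $(i'-i-1)c_1\sigma\le2R+2\sigma+\delta$, which proves \eqref{eq:frostman}.

\emph{4. Estimate of the error.} Write $\sigma\sum_im_i=\sum_{j=0}^JS_j$. Here $S_0$ is the contribution of the times at which $f_\sigma(t,Z_i(t))\le1$, and $S_j$ that of the times at which $2^{j-1}<f_\sigma(t,Z_i(t))\le2^j$. By \eqref{eq:time},
\[
S_j\le C\sigma2^{j(1-\beta)}w_J\qquad(0\le j\le J).
\]
For $j\ge1$ we also have $S_j\le2^j\int_0^TN(t)\,dt$, where
\[
N(t)=\sigma\,\#\{i:t\in I_i,\ f_\sigma(t,Z_i(t))>2^{j-1}\}.
\]
The points $Z_i(t)$ with $t\in I_i$ lie in $B_{3r}(\gamma(t))$, so $N(t)\le Cr$ by \eqref{eq:frostman}. We use this bound when $\gamma(t)\in\Omega_j(t)$.

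Suppose instead that $\gamma(t)\notin\Omega_j(t)$. For an index $i$ counted in $N(t)$, let $R_i=\Delta_j(t,Z_i(t))$. Then $R_i\le3r$, and $R_i\ge\sigma$ by \eqref{eq:slow}. The ball $B^i=B_{R_i/2}(Z_i(t))$ lies in $B_{5r}(\gamma(t))$, and $R_i/2\le\Delta_j\le3R_i/2$ on it. In particular $\int_{B^i}\Delta_j^{-d}\,dx\ge c$. If $x\in B^i$, then $|x-Z_i(t)|\le\Delta_j(t,x)$. By \eqref{eq:frostman}, a point $x$ therefore lies in at most $C\Delta_j(t,x)/\sigma$ of these balls. Summing over $i$ gives
\[
N(t)\le C\int_{B_{5r}(\gamma(t))}\Delta_j^{1-d}\,\1_{\{\Delta_j\ge\sigma/2\}}\,dx.
\]
Thus $S_j\le C(ra_j+b_{\sigma,j})$. Insert both bounds in \eqref{eq:replace} and let $\delta\to0$.
\end{proof}

\section{Proof of Proposition \ref{p:cutoff}}

Given $r$, call a pair $(\sigma,j)$ with $\sigma\le r$ and $1\le j\le J=J(r)$ \emph{heavy} if
\begin{equation}\label{eq:heavy}
\sigma2^{j(1-\beta)}w_J>\e_{j,J}\,r.
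\end{equation}
Sum Lemma \ref{l:step} over $\sigma$, using the second entry of the minimum for heavy pairs and the first entry for the others. For the latter, the sum over $\sigma$ is geometric, so they contribute at most $Cr\sum_j\e_{j,J}\le C\e_0r$. If $e_r\le r/4$, Lemma \ref{l:coarse} gives
\begin{equation}\label{eq:lower}
\frac{\mathcal L_s}r\ge c_0-C\big(\e_0+w_J+\mathcal A_r+\mathcal B_r\big),
\end{equation}
where
\[
\mathcal A_r=\sum_{(\sigma,j)\text{ heavy}}a_j,\qquad\mathcal B_r=\frac1r\sum_{(\sigma,j)\text{ heavy}}b_{\sigma,j}.
\]
The constants in \eqref{eq:lower} do not depend on $\e_0$. We now fix $\e_0$ so that $C\e_0\le c_0/4$, and take $\gamma=X(\cdot,z)$.

\medskip
\noindent\emph{1. For a.e.\ $z$, $e_r/r\to0$ and $\mathcal A_r\to0$ as $r\to0$.} The flow preserves measure. So for a.e.\ $z$ we have $\int_0^TF(t,\gamma(t))^p\,dt<\infty$, and $\gamma(t)$ is a Lebesgue point of $\nabla u(t)$ for a.e.\ $t$. The first claim follows from \eqref{eq:moll} by dominated convergence.

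A heavy pair satisfies $1\le r/\sigma<2^jw_J/\e_{j,J}\le2^jj/\e_0$. For a given $j$ there are thus at most $Cj$ heavy pairs. There are none once $r$ is small, because $w_J/\e_{j,J}\to0$. Since $p>1$,
\[
\sum_jj\,a_j\le C\int_0^TF(t,\gamma(t))^p\,dt<\infty,
\]
and the second claim follows by dominated convergence.

\medskip
\noindent\emph{2. For a.e.\ $z$, $\sum_rw_{J(r)}\mathcal B_r<\infty$.} Fix $\sigma$ and $j$. If $(\sigma,j)$ is heavy for $r$, then $J(r)\ge j$. By \eqref{eq:heavy} and the monotonicity of the weights,
\[
w_{J(r)}\le w_j,\qquad r<\sigma2^{j(1-\beta)}w_j/\e_{j,j}.
\]
Summing over all such dyadic $r$, and using \eqref{eq:weights} and \eqref{eq:id}, we find
\[
\sum_rw_{J(r)}r^{d-1}\le Cw_j^d\,\e_{j,j}^{1-d}\,\sigma^{d-1}2^{j(d-1)(1-\beta)}\le C\sigma^{d-1}2^{j(p-1)}.
\]
Integration in $z$ turns the integral over $B_{5r}(\gamma(t))$ into $Cr^d$ times the integral over $\T^d$. Therefore
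\[
\begin{aligned}
\int_{\T^d}\sum_rw_{J(r)}\mathcal B_r\,dz
&\le C\sum_j2^{jp}\int_0^T\!\!\int_{\T^d\cap\Omega_j(t)}\Delta_j^{1-d}\sum_{\sigma\le2\Delta_j}\sigma^{d-1}\,dx\,dt\\
&\le C\sum_j2^{jp}\int_0^T|\T^d\cap\Omega_j(t)|\,dt\le C\int_0^T\!\!\int_{\T^d}F^p\,dx\,dt<\infty.
\end{aligned}
\]

\medskip
\noindent\emph{3. The cutoff.} Fix $z$ as in steps 1 and 2, and call $r$ \emph{good} if $\mathcal L_s\ge c_0r/4$. By \eqref{eq:lower} and step 1, every sufficiently small $r$ that is not good has $\mathcal B_r\ge c$. Step 2 and Lemma \ref{l:diverge} then show that
\begin{equation}\label{eq:good}
\sum_{r\text{ good}}w_{J(r)}=\infty.
\end{equation}

For good $r$ let
\[
\varphi_r=\min\{1,\ \mathsf d_s(\mathcal I,\cdot)/\mathcal L_s\}.
\]
This function is Lipschitz, vanishes on $\mathcal I$ and equals $1$ on $\mathcal O$. Comparing its values along jumps and along flights gives, almost everywhere,
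\[
|\nabla\varphi_r|\le\frac Cr,\qquad|\partial_t\varphi_r+u_s\cdot\nabla\varphi_r|\le\frac Cr(VH+sf_s).
\]
By \eqref{eq:moll}, the choice of $s$, \eqref{eq:id} and \eqref{eq:weights},
\[
sf_s+|u-u_s|\le Cs\min(F,2^J)\le Cr2^{(1-\beta-\nu)J}H=Cr2^{\theta J}H\le CVH.
\]
Consequently
\[
w_{J(r)}|D_t\varphi_r|\le CH\,\1_{\{r<|x-\gamma(t)|<2r\}}\quad\text{a.e.}
\]
These annuli are disjoint for different dyadic $r$. By \eqref{eq:good} there is a finite set of good scales $r\le\delta/2$ whose total weight $W=\sum w_{J(r)}$ is at least $C/\delta$. With the sum taken over this set, the function
\[
\chi=1-\frac1W\sum_rw_{J(r)}\varphi_r
\]
takes values in $[0,1]$, equals $1$ near the graph of $\gamma$, vanishes where $|x-\gamma(t)|\ge\delta$, and satisfies $|D_t\chi|\le\delta H$. Since $\delta<1/2$, it defines a function on $[0,T]\times\T^d$ with the same properties. This proves Proposition \ref{p:cutoff}, and with it Theorem \ref{thm:main}. \qed

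\end{document}
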